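\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gnp}{\mathcal G(n,p)}
\newcommand{\Gknp}{\mathcal G^{(k)}(n,p)}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}

\title{Computational thresholds for clique factors in random graphs and perfect matchings in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming that the sparse Learning with Errors problem is hard, we show that the Johansson--Kahn--Vu theorem has no algorithmic version. For every strictly $1$-balanced graph or hypergraph $F$ with at least three vertices, no polynomial-time algorithm finds an $F$-factor even when the edge probability exceeds the threshold by a small power of $n$. In the two central cases we determine the exponent at which the problem becomes easy. For $K_r$-factors in $\Gnp$ this happens at $p=n^{-2r/((r-1)(r+2))+o(1)}$, so Krivelevich's exponent $3/5$ for triangle factors is optimal for efficient algorithms. For perfect matchings in the random $k$-uniform hypergraph (Shamir's problem) it happens at $n^{k/2+o(1)}$ edges, although $O(n\log n)$ edges suffice for existence.

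The lower bounds are average-case reductions and apply to all polynomial-time algorithms. They combine a Resampling Lemma, which moves the cliques of a random graph to positions dictated by the input without changing its distribution, with the Kostochka--Yancey bound for colour-critical graphs.
\end{abstract}

\section{Introduction}

Let $\Gknp$ be the random $k$-uniform hypergraph ($k$-graph for short) on $[n]$ in which the $k$-sets are edges independently with probability $p$, and let $\Gnp$ be the case $k=2$. An \emph{$F$-factor} is a collection of vertex-disjoint copies of $F$ covering all vertices. Write $m_1(F)$ for the maximum of $e(F')/(v(F')-1)$ over subgraphs $F'$ with at least two vertices, and call $F$ \emph{strictly $1$-balanced} if only $F$ attains it. Johansson, Kahn and Vu \cite{JKV} proved that for such $F$ the threshold for an $F$-factor is $n^{-1/m_1(F)}(\log n)^{1/e(F)}$. This gives $n^{-2/3}(\log n)^{1/3}$ for triangle factors and, when $F$ is a single edge, solves Shamir's problem on perfect matchings. Sharper \cite{Heckel,Kahn,Riordan} and far more general \cite{FKNP,PP} results followed. None of these proofs gives an efficient way to find the factor.

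For several Hamiltonian structures the absorbing method closes most of the gap between existence and construction. Improving on \cite{ABKP,KO}, Nenadov and \v Skori\'c \cite{NS} found powers of Hamilton cycles and tight Hamilton cycles in quasi-polynomial time within a polylogarithmic factor of the threshold, and asked how close polynomial-time algorithms can get. For tight cycles, Allen, Koch, Parczyk and Person \cite{AKPP} got within a factor $O(\log^3n)$. Nothing comparable is known for clique factors or perfect matchings. For triangle factors, the best bound we know of that comes from a direct construction is still $p=O(n^{-3/5})$, proved by Krivelevich \cite{Kri} in 1997.

We show that this difference is inherent. Any such result must be conditional, since factors can be found efficiently if $\mathrm P=\mathrm{NP}$. Our assumption is the sparse form of Regev's Learning with Errors (LWE) problem \cite{Regev}. A \emph{$t$-sparse vector} is an element of $\{0,\pm1\}^N$ with exactly $t$ nonzero entries. Let $q=q(N)\ge2$ be an integer and let $\chi$ be a distribution on $\Z$ with mean $0$ and standard deviation $\sigma=\sigma(N)$. We are given samples $(\ba_j,b_j)$, where the $\ba_j$ are independent uniformly random $t$-sparse vectors. In the \emph{null} case the $b_j$ are independent and uniform in $\Z_q$. In the \emph{planted} case
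$$
b_j=\langle \ba_j,\mathbf s\rangle+\xi_j \pmod q,
$$
where $\mathbf s\in\Z_q^N$ is uniformly random and the $\xi_j\sim\chi$ are independent. The \emph{advantage} of an algorithm is the difference between its acceptance probabilities in the two cases.

\begin{hypothesis}[Sparse LWE]\label{hyp}
For all $t\ge3$ and $\eps,C>0$ there are $q$ and $\chi$ with $\sigma/q\le N^{-C}$ such that every polynomial-time algorithm given $N^{t/2-\eps}$ samples has advantage $o(1)$.
\end{hypothesis}

Sparse LWE is the analogue of the noisy $t$-XOR problem \cite{Alekhnovich}. It was introduced by Jain, Lin and Saha \cite{JLS}, who take the nonzero coefficients to be uniform in $\Z_q\setminus\{0\}$; we treat that version in Theorem \ref{thm:uniform}. Bangachev, Bresler, Tiegel and Vaikuntanathan \cite{BBTV} allow other coefficient distributions and prove lower bounds against low-degree tests when there are fewer than $N^{t/2}$ samples. See \cite{ABK} for algorithms and \cite{BH} for reductions between different values of $t$. For constant $t$ the hypothesis is not known to follow from the hardness of ordinary LWE.

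Our first result determines the computational threshold for clique factors up to a factor $n^{o(1)}$.

\begin{theorem}\label{thm:clique}
Let $r\ge3$, $\eps>0$ and $d_r=\frac{(r-1)(r+2)}{2r}$.
\begin{enumerate}[(i)]
\item If $p\ge n^{-1/d_r+\eps}$, then a deterministic polynomial-time algorithm a.a.s.\ finds a $K_r$-factor in $\Gnp$.
\item If $p\le n^{-1/d_r-\eps}$ and Hypothesis \ref{hyp} holds, then every polynomial-time algorithm a.a.s.\ fails to find a $K_r$-factor in $\Gnp$.
\end{enumerate}
\end{theorem}

As $d_r>r/2=m_1(K_r)$, there is a polynomial range of $p$ in which $K_r$-factors exist but cannot be found. For triangles it runs from $n^{-2/3}$ to Krivelevich's $n^{-3/5}$. For Shamir's problem the range is much wider.

\begin{theorem}\label{thm:matching}
Let $k\ge3$ and $\eps>0$.
\begin{enumerate}[(i)]
\item If $p\ge n^{-k/2+\eps}$, then a deterministic polynomial-time algorithm a.a.s.\ finds a perfect matching in $\Gknp$.
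\item If $p\le n^{-k/2-\eps}$ and Hypothesis \ref{hyp} holds, then every polynomial-time algorithm a.a.s.\ fails to find a perfect matching in $\Gknp$.
\end{enumerate}
\end{theorem}

In fact, perfect matchings in graphs are the only strictly $1$-balanced case without such a gap.

\begin{theorem}\label{thm:general}
Let $k\ge2$ and let $F$ be a strictly $1$-balanced $k$-graph with $r\ge3$ vertices. There is $\eps>0$ such that if $p\le n^{-1/m_1(F)+\eps}$ and Hypothesis \ref{hyp} holds, then every polynomial-time algorithm a.a.s.\ fails to find an $F$-factor in $\Gknp$.
\end{theorem}

Finally, we give a reduction from the original distribution of \cite{JLS}.

\begin{theorem}\label{thm:uniform}
Let $F$, $r$ and $p$ be as in Theorem \ref{thm:general}, and suppose that a polynomial-time algorithm finds an $F$-factor in $\Gknp$ with probability bounded away from zero. Let $N\le q\le N^{O(1)}$ and $\sigma^2\le q/(N\log^2N)$. Then $r$-sparse LWE with nonzero coefficients uniform in $\Z_q\setminus\{0\}$ can be solved in polynomial time, with advantage $1-o(1)$, from $Nq^2$ samples.
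\end{theorem}

For instance, if $q=N^{1.1}$ and $\sigma=N^{0.01}$ then $N^{3.2}$ samples suffice, which is polynomially fewer than $N^{r/2}$ when $r\ge7$.

The algorithms in Theorems \ref{thm:clique} and \ref{thm:matching} are standard applications of absorption, included to show that the exponents are right. The contribution of the paper is the lower bounds. Evidence for the hardness of search problems in random graphs usually comes from the overlap gap property \cite{Gamarnik}, which excludes only stable algorithms. The work closest in spirit to ours is that of Vafa and Vaikuntanathan \cite{VV}, who derive the hardness of the symmetric perceptron and of number partitioning from lattice problems. We are not aware of an earlier reduction for finding a spanning structure in a random graph.

The paper is organized as follows. After an overview of the reduction, Section \ref{sec:def} converts sparse LWE into a convenient combinatorial form. Section \ref{sec:resampling} contains the Resampling Lemma. In Section \ref{sec:tying} we use it to hide an LWE instance in a random (hyper)graph. Section \ref{sec:absorbers} describes the absorbers used by the algorithms. The four theorems are proved in Section \ref{sec:main}, and Section \ref{sec:remarks} lists open problems.

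\subsubsection*{Notation}
An event holds \emph{a.a.s.}\ if its probability tends to $1$. We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$, and $G-P$ for $G$ with the edges of $P$ deleted. When discussing $F$-factors we assume that $v(F)$ divides $n$. Algorithms may be randomized, and $p(n)$ and $q(N)$ are assumed to be computable in polynomial time. We ignore the exponentially small errors in sampling from standard distributions, and omit inessential floors. \emph{Random} vectors, words and maps are always independent and uniform. The standard basis vectors are $\be_1,\be_2,\dots$.

\subsection{Overview of the reduction}

The indicator vectors of the edges of a perfect matching add up to the all-ones vector. Perfect matchings in two independent random $k$-graphs therefore give a vanishing combination of random sparse vectors with coefficients $\pm1$. The same combination of the $b_j$ is small in the planted case and uniform in the null case. This is all that is needed for Theorem \ref{thm:matching}(ii).

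For triangle factors we would like to label the vertices of $\Gnp$ with vectors so that the labels of each triangle add up to an input vector. The couplings of Riordan \cite{Riordan} and Heckel \cite{Heckel} find a random hypergraph inside the family of cliques of $\Gnp$. We need the opposite inclusion, because the algorithm may use any clique it likes, and we need to produce it efficiently. Moreover, near $p=n^{-3/5}$ the triangles are far from independent: almost $n$ pairs of them share an edge, and there are polynomially many copies of $K_4$.

We start with a true sample of $\Gnp$, leave the overlapping triangles where they are, and fit the labels to them. Below $n^{-3/5}$ their union has components of bounded size. If a component is $3$-colourable, we give each colour class a single label, so that one input vector serves all its triangles. Otherwise we label all its vertices with zero. We then move the remaining triangles, one at a time, to positions dictated by the input, in a way that preserves the distribution of the graph.

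Two further issues arise. First, a clique through a vertex labelled zero needs a sparser input vector. Such vectors are scarce, so there must be few of these vertices. This follows from the Kostochka--Yancey theorem, in which the edge density of the sparsest $(r+1)$-critical graphs is precisely $d_r$. Second, for $r\ge4$ there can be more than $n$ pairs of cliques sharing an edge, so we have to move whole trees of cliques at once.

\section{Relations, words and labellings}\label{sec:def}

A \emph{relation} among elements $y_1,\dots,y_m$ of an abelian group is a vector $\bz\in\Z^m$ such that $\sum z_jy_j=0$ and $z_j=1$ for some $j$. Its \emph{weight} is $\sum|z_j|$. Finding a relation of small weight is a form of Ajtai's short integer solution problem \cite{Ajtai}. We use Hypothesis \ref{hyp} only through the following well-known observation.

\begin{lemma}\label{lem:relation}
Assume Hypothesis \ref{hyp}, and let $t\ge3$ and $\eps,C>0$. Given $N^{t/2-\eps}$ random $t$-sparse vectors in dimension $N$, every polynomial-time algorithm a.a.s.\ fails to find a relation of weight at most $N^C$ among them.
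\end{lemma}
\begin{proof}
Take $q$ and $\chi$ from the hypothesis, with $C+1$ in place of $C$. Run the algorithm on the $\ba_j$, and let $\rho$ be its success probability. Accept if it returns such a relation $\bz$ and $\sum z_jb_j$ is within $q/8$ of a multiple of $q$. In the planted case this sum is congruent to $\sum z_j\xi_j$, which has mean $0$ and standard deviation at most $q/N$, so we accept with probability $\rho-o(1)$. In the null case the sum is uniform in $\Z_q$, so we accept with probability at most $\rho/2$. Hence $\rho=o(1)$.
\end{proof}

An \emph{alphabet} is a finite set $A$ of \emph{letters}, each with a \emph{value} in some abelian group, together with an involution $w\mapsto\overline w$ which negates values. We require that there is a \emph{zero letter}, that is, a letter of value $0$. A \emph{word} is a tuple of letters, and its value is the sum of their values. Our main example is
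$$
A_N=\{\pm\be_1,\dots,\pm\be_N\}^2,
$$
where the value of a pair is its sum. It has $4N^2$ letters, of which $2N$ are zero letters.

The next lemma turns sparse vectors into words. Adding equations so that variables cancel is a standard device; see Bresler and Harbuzova \cite{BH} for its use in average-case reductions. We identify $\Z^N$ with the first $N$ coordinates of the larger space.

\begin{lemma}\label{lem:words}
Let $r\ge3$, $0<\delta<1$ and $t=2r$. There is a polynomial-time algorithm which, given $N^{r-\delta/(2t)}$ random $t$-sparse vectors in dimension $(\binom t2+1)N$, outputs $N^{r-\delta}$ random words of length $r$ over $A_N$. It a.a.s.\ also expresses the value of each word as a sum of $t$ input vectors, using no input vector twice.
\end{lemma}
\begin{proof}
Split the coordinates into blocks of size $N$: the first block, and one block $I_{ij}=I_{ji}$ for each pair $\{i,j\}\subseteq[t]$. A vector has \emph{type} $i$ if it has one nonzero entry in the first block and one in each $I_{ij}$ with $j\ne i$. Put $\gamma=2\delta/(3t)$. Each type has probability $\Omega(1)$, so a.a.s.\ we can keep the first $N^{t/2-\gamma}$ vectors of every type. The $t$ signed basis vectors that make up a vector of a given type are independent and uniform in their blocks.

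Call a $t$-tuple consisting of one kept vector of each type \emph{good} if its sum vanishes outside the first block. The number $Y$ of good tuples satisfies
$$
\E Y=N^{t(t/2-\gamma)}(2N)^{-\binom t2}=\Theta(N^{r-2\delta/3}).
$$
For $1\le j<t$, the expected number of ordered pairs of good tuples sharing exactly $j$ vectors is at most
$$
\E Y\cdot N^{(t-j)(t/2-\gamma)-\binom t2+\binom j2}=\E Y\cdot N^{-(t-j)((j-1)/2+\gamma)}=o(\E Y).
$$
Disjoint tuples are good independently. By the inequalities of Chebyshev and Markov, a.a.s.\ there are $(1-o(1))\E Y\ge N^{r-\delta}$ good tuples which meet no other good tuple. Select $N^{r-\delta}$ of them without looking at the first block. The restrictions of their vectors to the first block are then independent and uniform in $\{\pm\be_1,\dots,\pm\be_N\}$. Read in pairs, they form the required words. If there are too few tuples, we output fresh random words.
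\end{proof}

Let $U$ be a set with $|U|\ge|A|$. A labelling $\pi\colon U\to A$ is \emph{balanced} if the values of the labels add up to $0$ and each letter is used at most $h=\lfloor6|U|/|A|\rfloor$ times. We need two simple facts.

\begin{enumerate}[({L}1)]
\item A partial labelling of at most half of $U$ which uses each letter at most $|U|/|A|$ times extends to a balanced labelling. Indeed, for each vertex labelled $w$, give the label $\overline w$ to an unlabelled vertex. Split the rest into pairs and label them $(w,\overline w)$, with $w$ running cyclically through $A$. If one vertex remains, give it a zero letter. Each letter is used at most $3|U|/|A|+3$ times.
\item Let $\pi$ be balanced. To \emph{lift} a letter $w$, choose $i\in[h]$ at random and return the $i$th vertex labelled $w$, failing if there is none. The lift of a random letter succeeds with probability $|U|/(h|A|)\ge1/6$, and conditioned on success it is uniform in $U$.
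\end{enumerate}

\section{Resampling Lemma}\label{sec:resampling}

\begin{definition}
Let $\mathcal T$ be a finite family of pairwise non-isomorphic $k$-graphs without isolated vertices. A \emph{piece rule} is a polynomial-time computable map which assigns to each $k$-graph $G$ on $[n]$ a set $\cP(G)$ of edge-disjoint subgraphs, called \emph{pieces}. Each piece must be isomorphic to a member of $\mathcal T$, its \emph{type}, and we require that
\begin{equation}\label{eq:hereditary}
\cP(G-P)=\cP(G)\setminus\{P\}\qquad\text{for all }P\in\cP(G).
\end{equation}
We write $G^\circ$ for $G$ with the edges of all pieces deleted. A \emph{proposal} of type $\Gamma\in\mathcal T$ is a random map $V(\Gamma)\to[n]$, not necessarily injective.
\end{definition}

The following lemma replaces every piece by the image of a proposal. The procedure is one sweep of a Gibbs sampler. Its cost can be bounded with no information about the structure of the random graph.

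\begin{lemma}[Resampling Lemma]\label{lem:resampling}
Fix a piece rule and let $p\le1/2$. Suppose we are given $G\sim\Gknp$ and, independently, an infinite sequence of proposals of each type. There is an algorithm, polynomial in $n$ and in the number of proposals it reads, which outputs a $k$-graph $G^*$ such that
\begin{enumerate}[(i)]
\item $G^*\sim\Gknp$;
\item $(G^*)^\circ=G^\circ$, and the pieces of $G^*$ are images of distinct proposals;
\item the expected number of proposals of type $\Gamma$ that are read is at most $n^{v(\Gamma)}(2p)^{e(\Gamma)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a map $\varphi\colon V(\Gamma)\to[n]$ \emph{valid} for a $k$-graph $H$ if it is injective, $\varphi(\Gamma)$ has no edge in $H$, and $\varphi(\Gamma)$ is a piece of $H\cup\varphi(\Gamma)$. Let $\nu_\Gamma(H)$ be the number of valid maps. Order the pieces of $G$ at random as $P_1,\dots,P_m$. For $i=1,\dots,m$, let $H$ be the current $k$-graph minus $P_i$. Read proposals of the type of $P_i$ until one is valid for $H$, and replace $P_i$ by its image. A valid map exists, since $P_i$ itself is the image of one. By \eqref{eq:hereditary} the step changes no other piece, which gives (ii).

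Condition on $G^\circ$ and on the sequence of types. Let $\Omega$ be the set of sequences $(P'_1,\dots,P'_m)$ with these types whose members are edge-disjoint from $G^\circ$ and list, without repetition, the pieces of $G^\circ\cup P_1'\cup\dots\cup P'_m$. All these unions have the same number of edges, so initially $(P_1,\dots,P_m)$ is uniform in $\Omega$. Every copy of $\Gamma$ is the image of the same number of maps. Hence, by \eqref{eq:hereditary}, step $i$ chooses $P_i$ uniformly among all subgraphs that keep the sequence in $\Omega$. The sequence therefore stays uniform in $\Omega$, which gives (i).

Given $H$, a step of type $\Gamma$ reads $n^{v(\Gamma)}/\nu_\Gamma(H)$ proposals in expectation. As the distribution of the sequence is the same before every step, the expectation in (iii) equals
$$
\E\sum_{P\in\cP(G),\,P\cong\Gamma}\frac{n^{v(\Gamma)}}{\nu_\Gamma(G-P)}
=\sum_H\sum_P\Pr[G=H]\Big(\frac p{1-p}\Big)^{e(\Gamma)}\frac{n^{v(\Gamma)}}{\nu_\Gamma(H)}.
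$$
On the right, $P$ runs over the images of the maps valid for $H$. There are at most $\nu_\Gamma(H)$ of them, and (iii) follows.
\end{proof}

\section{Tying a random graph to random words}\label{sec:tying}

\begin{definition}
Let $F$ be a $k$-graph. To \emph{tie} a $k$-graph $G$ on $[n]$ to a list of words over $A$ is to give a labelling $\pi\colon[n]\to A$ and to assign words from the list to some of the copies of $F$ in $G$, so that
\begin{enumerate}[({T}1)]
\item the values of all $n$ labels add up to $0$;
\item the values of the labels of each copy of $F$ add up to the value of its word, or to $0$ if it has no word;
\item for some vertex $v$, every copy of $F$ containing $v$ has a word which is assigned to no other copy.
\end{enumerate}
\end{definition}

Suppose that $G$ is tied to a list and that we are given an $F$-factor of $G$. Let $z_j$ be the number of copies in the factor which are assigned the $j$th word. Then $\bz$ is a relation of weight at most $n$ among the values of the words.

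We say that an algorithm \emph{ties $\Gknp$} to its input if it runs in polynomial time, outputs a $k$-graph whose distribution is within total variation distance $o(1)$ of $\Gknp$, and a.a.s.\ ties this $k$-graph to the input words. The rest of the section proves the following two lemmas.

\begin{lemma}\label{lem:tie_clique}
For every $r\ge3$ there are $\alpha,\delta\in(0,1)$ such that the following holds for $F=K_r$, $\eps>0$, $p\le n^{-1/d_r-\eps}$ and $N=\lceil n^\alpha\rceil$. There is an algorithm which ties $\Gnp$ to $N^{r-\delta}$ random words of length $r$ over $A_N$.
\end{lemma}

\begin{lemma}\label{lem:tie_general}
For every strictly $1$-balanced $k$-graph $F$ with $r\ge3$ vertices there are $\eps>0$ and $0<\eta\le1/2$ such that the following holds for $p\le n^{-1/m_1(F)+\eps}$ and any given alphabet $A$ with $|A|\le n/2$. There is an algorithm which ties $\Gknp$ to a list of $n^{9/8}$ random words of length $r$ and $n^{1-\eta/4}$ random words of length $r-1$. It assigns no word to two copies of $F$.
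\end{lemma}

In both proofs we analyse an ideal run with an unlimited supply of words. We then check that a.a.s.\ it uses only the words available. If one of the a.a.s.\ properties below fails, the actual algorithm gives up, while the ideal run continues with freshly sampled proposals. The output of the ideal run has exactly the right distribution, and the two runs a.a.s.\ agree.

\subsection{Proof of Lemma \ref{lem:tie_clique}}

Write $d=d_r$, $\theta=\frac{r-2}{r+2}$ and $f(H)=v(H)-e(H)/d$. Then $f(K_r)=1+\theta$, and in $G\sim\Gnp$ we have
\begin{equation}\label{eq:count}
\E[\text{number of copies of }H]\le n^{f(H)-\eps e(H)}.
\end{equation}

By a \emph{clique} we mean a copy of $K_r$. Consider the equivalence relation on the cliques of $G$ generated by sharing an edge. The union of the cliques in one class is a \emph{cluster}, and distinct clusters are edge-disjoint. A \emph{clique tree} is a union of cliques $C_1,\dots,C_u$ in which each $C_i$ with $i\ge2$ has exactly two vertices in $C_1\cup\dots\cup C_{i-1}$, and these two are adjacent there.

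The pieces of $G$ are the clusters which are clique trees with $u\le r/2$. Deleting the edges of a cluster leaves all other clusters unchanged, so this is a piece rule. Let $X$ be the union of the clusters which are not pieces. It is determined by $G^\circ$.

\begin{claim}\label{cl:cluster}
The only cliques in a clique tree are $C_1,\dots,C_u$. Every cluster $H$ which is not a piece satisfies $f(H)\le1$.
\end{claim}
\begin{proof}
Let $S$ be a set of $r$ vertices of a clique tree which is not the vertex set of any $C_i$. Take the least $i$ with $S\subseteq V(C_1\cup\dots\cup C_i)$. Let $S_1$ consist of the vertices of $S$ that first appear in $C_i$, and let $S_2=S\setminus V(C_i)$. Both sets are nonempty, and $|S_1|+|S_2|\ge r-2$. No edge joins them, because later cliques add no edges between existing vertices. Thus
\begin{equation}\label{eq:missing}
S\text{ contains at least }\max\{1,r-3\}\text{ non-adjacent pairs},
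\end{equation}
which proves the first assertion.

Now build $H$ one clique at a time, each sharing an edge with the union so far. A clique with $j$ vertices in that union increases $f$ by at most
$$
g(j)=r-j-\frac{\binom r2-\binom j2}{d}=-\frac{(r-j)(rj-2r+2)}{(r-1)(r+2)}.
$$
Since $2\le j\le r$, the value of $f$ never increases. It starts at $1+\theta$, so it suffices to find a total decrease of $\theta$.

We have $g(2)=-2\theta/(r-1)$, so we are done if the first $\lfloor r/2\rfloor$ additions exist and all have $j=2$. Otherwise, as $H$ is not a piece, one of these additions has $j\ge3$. Consider the first such addition, which is made to a clique tree. Here $r\ge4$, because two distinct triangles do not share three vertices. If $j\le r-1$, then $g(j)\le-\theta$, since $g$ is convex, $g(3)=-\frac{r-3}{r-1}\le-\theta$ and $g(r-1)=-\theta$. If $j=r$, then by \eqref{eq:missing} the decrease is at least $(r-3)/d$. This is at least $\theta$, since $r^2-3r-2\ge0$.
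\end{proof}

A graph is \emph{$(r+1)$-critical} if it is not $r$-colourable but all its proper subgraphs are.

\begin{theorem}[Kostochka and Yancey \cite{KY}]\label{thm:KY}
If $r\ge3$ and $J$ is $(r+1)$-critical, then
$$
e(J)\ge\frac{(r+2)(r-1)v(J)-(r+1)(r-2)}{2r}.
$$
\end{theorem}

In our notation this says that $f(J)\le\frac{(r+1)(r-2)}{(r-1)(r+2)}=1-1/d$.

\begin{claim}\label{cl:X}
A.a.s.\ every component of $X$ has fewer than $3/\eps$ edges, $v(X)\le n^{1-\eps}$, and at most $n^{1-1/d}$ vertices lie in components of $X$ which are not $r$-colourable.
\end{claim}
\begin{proof}
Build a component one cluster at a time, each meeting the union $Y$ of the earlier ones. A new cluster $H$ shares a vertex but no edge with $Y$, so $f(Y\cup H)\le f(Y)+f(H)-1$. By Claim \ref{cl:cluster}, all these unions satisfy $f\le1$. If we add each cluster clique by clique, as in the previous proof, then all intermediate graphs satisfy $f\le2+\theta<3$.

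A component with at least $3/\eps$ edges would thus contain a graph without isolated vertices, with $f<3$, and with between $3/\eps$ and $3/\eps+\binom r2$ edges. There are finitely many such graphs, and by \eqref{eq:count} a.a.s.\ none of them appears.

Every component is therefore a copy of one of finitely many graphs with $f\le1$ and at least three edges. By Theorem \ref{thm:KY}, every component which is not $r$-colourable contains one of finitely many graphs with $f\le1-1/d$ and at least one edge. The last two assertions follow from \eqref{eq:count} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tie_clique}]
Choose $\alpha$ with
$$
\frac2{r+2}<\alpha<\min\Big\{\frac1d,\frac12\Big\},
$$
and define $\delta$ by $r-r\delta=(1+\theta)/\alpha$. As $1+\theta=2r/(r+2)$, we have $0<\delta<1$. Moreover,
\begin{equation}\label{eq:budget}
n^{1+\theta}\le N^{r-r\delta}.
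\end{equation}
Write $A=A_N$ and split the words into two halves. Sample $G\sim\Gnp$ and assume that it is as in Claim \ref{cl:X}.

\emph{The labelling.} For each $r$-colourable component of $X$, fix a proper $r$-colouring and take a new word $(w_1,\dots,w_r)$ from the first half. There are enough words by \eqref{eq:budget}. Label the vertices of colour $i$ with $w_i$, and assign the word to all cliques of the component. Label the vertices of the other components with zero letters, using the $2N$ zero letters as evenly as possible, and assign no word to their cliques. Then (T2) holds for all cliques in $X$.

Each colourable component uses a given letter with probability at most $r/|A|$, independently of the others, and then only $O(1)$ times. There are at most $n^{1-\eps}$ components, and $n/|A|=\Theta(n^{1-2\alpha})$. By Chernoff's inequality, a.a.s.\ these components use every letter $o(n/|A|)$ times. The other components use a letter at most $n^{1-1/d}/N+1$ times, which is also $o(n/|A|)$ because $\alpha<1/d$. By (L1) the labelling extends to a balanced labelling $\pi$ of $[n]$, so (T1) holds.

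\emph{The proposals.} From the second half of the words we produce $n^{1+\theta}$ proposals of each type. In each of them, the labels of the image of every clique will form an input word that is used for no other clique.

If $r=3$, the only type is a triangle. We read one word at a time and lift its letters, discarding the word if a lift fails. By (L2) this produces proposals, and by \eqref{eq:budget} a.a.s.\ $O(N^{3-3\delta})$ words suffice.

Let $r\ge4$ and $\lambda=N^{-2\delta}$. Cut the words into batches whose sizes are independent Poisson variables with mean $\lambda|A|^2$. The \emph{prefix} of a word is the pair of its first two letters, and a \emph{cell} consists of the words with a given prefix in a given batch. The cells are independent, and their sizes are Poisson with mean $\lambda$. To \emph{look up} a prefix, open its first unopened cell and return the first word in it, failing if the cell is empty. Independently of the past, a lookup succeeds with probability $1-e^{-\lambda}\ge\lambda/2$, and the last $r-2$ letters it returns are random.

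An \emph{attempt} for a clique tree $C_1\cup\dots\cup C_u$ proceeds as follows. Give two vertices of $C_1$ random letters. For $i=1,\dots,u$, exactly two vertices of $C_i$ already have letters; look up this prefix, and give the remaining letters of the returned word to the other vertices of $C_i$. Finally, lift the letters of all vertices. The attempt is abandoned at the first failure. The success probability of a lookup does not depend on the prefix, so conditioned on success so far, the letters are independent and uniform. By (L2), a successful attempt yields a uniformly random map to $[n]$. Attempts are independent, and since $u\le r/2$, each succeeds with probability $\Omega(N^{-r\delta})$. By \eqref{eq:budget}, making $N^r\log N$ attempts for each type a.a.s.\ gives enough proposals.

An attempt looks up a given prefix with probability $O(N^{-4})$, and at most $r$ times. The expected number of lookups of that prefix is therefore $O(N^{r-4}\log N)$. By Chernoff's inequality, a.a.s.\ no prefix is looked up more than $T=N^{r-4+\delta}/100$ times. So only the first $T$ batches are needed. Their total size is Poisson with mean $T\lambda|A|^2=0.16N^{r-\delta}$, and a.a.s.\ they fit into the second half of the words.

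\emph{The output.} Conditioned on $G$ and $\pi$, the proposals are independent and uniform, so they are independent of $G$. Apply the Resampling Lemma and output $G^*$. A clique tree has $f\le1+\theta$, so the expected number of proposals read is $O(n^{1+\theta-\eps})$, and a.a.s.\ we have enough. As $(G^*)^\circ=G^\circ$, every clique of $G^*$ lies in $X$ or in a piece. In the latter case, by Claim \ref{cl:cluster}, it is the image of some $C_i$ under a proposal, and we assign it the word used for $C_i$. Now (T2) holds for all cliques, and (T3) holds for any vertex outside $X$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tie_general}}

For general $F$ we have no substitute for Theorem \ref{thm:KY}. Close to the threshold, however, we can afford to label all overlapping copies with zero.

Put $f(H)=v(H)-e(H)/m_1(F)$, so that $f(F)=1$. As $F$ is strictly $1$-balanced, it has no isolated vertices, and there is $0<\eta\le1/2$ such that $f(J)\ge1+\eta$ for every proper subgraph $J$ containing an edge. Let $\eps=\eta/(5e(F))$. Then
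\begin{equation}\label{eq:pF}
p^{e(F)}\le n^{-(r-1)+\eta/5}.
\end{equation}

Given $G$, let $B_0$ be the set of vertices of all copies of $F$ that share an edge with another copy. Let $B=B(G)$ be the smallest superset of $B_0$ which contains every copy of $F$ having at least two vertices in it. The pieces of $G$ are the copies of $F$ not contained in $B$. A piece $P$ shares no edge with another copy and has at most one vertex in $B$. Deleting its edges thus destroys no other copy, and $B(G-P)=B(G)$. Hence we have a piece rule, and $B(G)=B(G^\circ)$.

\begin{claim}\label{cl:B}
If $G\sim\Gknp$, then a.a.s.\ $|B|=O(n^{1-\eta/2})$.
\end{claim}
\begin{proof}
Let $b=\lceil n^{1-\eta/2}\rceil$. If two distinct copies intersect in a subgraph $J$ containing an edge, then their union has $f=2-f(J)\le1-\eta$. So $\E|B_0|=O(n^{1-\eta+2\eta/5})=o(b)$, and a.a.s.\ $|B_0|\le b$.

We obtain $B$ from $B_0$ by repeatedly adding a copy which has at least two vertices, but not all, in the current set. These copies are pairwise edge-disjoint, and each adds at most $r-2$ vertices. If the process lasts $2b$ steps, then some set of $s=(2r-3)b$ vertices contains $2b$ edge-disjoint copies of $F$. By \eqref{eq:pF}, the probability that such a set exists is at most
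$$
\binom ns\frac{(s^rp^{e(F)})^{2b}}{(2b)!}
\le\bigg(O(1)\Big(\frac nb\Big)^{2r-3}\Big(\frac bn\Big)^{2r-2}n^{2\eta/5}\bigg)^b
=\big(O(n^{-\eta/10})\big)^b=o(1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tie_general}]
Sample $G\sim\Gknp$ and assume that $B$ is as in Claim \ref{cl:B}. Label all of $B$ with a zero letter, and take a balanced labelling of $U=[n]\setminus B$. This gives (T1).

To produce a proposal, first send each vertex of $F$, independently with probability $|B|/n$, to a random vertex of $B$. Suppose that $i$ vertices are sent to $B$. If $i\ge2$, send the others to random vertices of $U$. If $i\le1$, read new words of length $r-i$ until all letters of one of them lift successfully to $U$, and send the remaining vertices to these lifts. By (L2) the resulting maps are independent and uniform, whatever $G$ is.

Produce $n^{1+\eta/5}\log n$ proposals. In expectation this uses $O(n^{1+\eta/5}\log n)=o(n^{9/8})$ words of length $r$ and $O(n^{1+\eta/5-\eta/2}\log n)=o(n^{1-\eta/4})$ words of length $r-1$. So a.a.s.\ there are enough words. By \eqref{eq:pF}, a.a.s.\ there are also enough proposals for the Resampling Lemma, whose output $G^*$ we return.

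Since $B(G^*)=B$, every copy of $F$ in $G^*$ either lies in $B$ or is the image of a proposal with $i\le1$. Copies of the first kind get no word, and those of the second get the word that was lifted. Then (T2) holds, and (T3) holds for any vertex of $U$.
\end{proof}

\section{Absorbers}\label{sec:absorbers}

Let $Q$ be a $k$-graph with a tuple $\bx$ of \emph{roots} spanning no edge. Following \cite{NS}, let $m(Q,\bx)$ be the maximum of
$$
\frac{e(H)}{v(H)-\max\{1,|V(H)\cap\bx|\}}
$$
over subgraphs $H\subseteq Q$ with an edge which contain either all or none of the roots. The algorithms rely on the following special case of the Connecting Lemma.

\begin{lemma}[Nenadov and \v Skori\'c \cite{NS}]\label{lem:connecting}
Fix $\eps>0$ and a rooted $k$-graph $(Q,\bx)$ with $v(Q)\ge|\bx|+2$. Let $W\subseteq[n]$ have size $\Omega(n)$ and let $p\ge n^{-1/m(Q,\bx)+\eps}$. Then a.a.s.\ $\Gknp$ has the following property. For any family of at most $|W|/(4v(Q))$ disjoint $|\bx|$-tuples outside $W$, there are vertex-disjoint copies of $Q$, one rooted at each tuple, with all other vertices in $W$. A greedy algorithm finds them in polynomial time.
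\end{lemma}

An \emph{$F$-absorber} is a rooted $k$-graph $(Q,\bx)$ with $|\bx|=v(F)$ such that $Q$ has an $F$-factor, and so does $Q$ with the roots removed. The first construction below uses chains of near-cliques, as in Krivelevich's work on triangles \cite{Kri}. The second uses graphs of large girth, as in Ferber and Kwan \cite{FK}.

\begin{lemma}\label{lem:absorber}
Let either $F=K_r$ and $d=d_r$ with $r\ge3$, or let $F$ be a single $k$-edge and $d=2/k$ with $k\ge3$. For every $\gamma>0$ there is an $F$-absorber with $m(Q,\bx)\le d+\gamma$.
\end{lemma}
\begin{proof}
Let $\ell$ be large, and first let $F=K_r$. A \emph{chain} consists of vertices $y_0,\dots,y_\ell$ and disjoint copies $D_1,\dots,D_\ell$ of $K_{r-1}$, with $D_j$ joined completely to $y_{j-1}$ and $y_j$. Take $r$ disjoint chains, let their vertices $y_0$ be the roots, and put a clique on their vertices $y_\ell$. The cliques $D_j+y_j$ cover everything except the roots. The cliques $D_j+y_{j-1}$ together with the last clique cover everything.

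Every block of $Q$ is contained in $K_{r+1}$ minus an edge, a graph with $m_1=d$. Hence every nonempty subgraph $H$ satisfies $e(H)\le d(v(H)-1)$. Consider a connected subgraph with $u$ non-root vertices. If it has at most one root, then it has at most $du$ edges. Otherwise $u\ge\ell$, and it has at most $d(u+r)$ edges. Thus $m(Q,\bx)\le d(1+r/\ell)$.

Now let $F$ be a $k$-edge. Take a $k$-regular bipartite graph $R$ of girth greater than $\ell$ (see \cite{ES}) and a vertex $y$ of $R$. The vertices of $Q$ are the edges of $R$, and the roots are the edges at $y$. The edges of $Q$ are the stars of the vertices other than $y$. The two sides of $R$ give the two required perfect matchings. The stars of a set $S$ of $s$ vertices cover $ks-e(R[S\cup\{y\}])$ non-roots. If $s<\ell$, this is at least $(k-1)s$, as $R[S\cup\{y\}]$ is a forest. In general it is at least $k(s-1)/2$. The same two bounds hold for $ks-e(R[S])-1$, which is one less than the number of all covered vertices. Thus $m(Q,\bx)\le\frac2k\cdot\frac\ell{\ell-1}$.
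\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:clique}(i) and Theorem \ref{thm:matching}(i)]
Let $F$ and $d$ be as in Lemma \ref{lem:absorber} and put $r=v(F)$, so that $p\ge n^{-1/d+\eps}$. Choose an absorber $(Q,\bx)$ with $1/m(Q,\bx)\ge1/d-\eps/2$. We arrange copies of it along a bounded-degree template, an idea due to Montgomery \cite{Montgomery}.

Let $Z=\{1,\dots,\lfloor\gamma n\rfloor\}$ for a small constant $\gamma>0$, and let $W$ be the set of odd elements of $Z$. Call an $r$-subset of $Z$ \emph{short} if its largest and smallest elements differ by less than $2r$. Each vertex lies in a bounded number of short sets, so these split into $c=c(r)$ families of disjoint sets. Apply Lemma \ref{lem:connecting} to each family, using $c$ fixed disjoint sets of size $n/(2c)$ outside $Z$. If $\gamma$ is small enough, we obtain an absorber rooted at every short set, and their sets of non-root vertices are disjoint.

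Since $m_1(F)\le d$, a standard application of Janson's inequality \cite{JLR} shows that a.a.s.\ every set of $|W|/(4r)$ vertices contains a copy of $F$. We can thus greedily cover all but at most $|W|/(4r)$ of the vertices outside $Z$ and the absorbers with disjoint copies of $F$. Cover the rest using vertices of $W$, by Lemma \ref{lem:connecting} applied to $F$ with a single root. This is possible because then $m(F,\bx)=m_1(F)$.

Let $Z'$ be the uncovered part of $Z$. Its size is divisible by $r$, and it contains all even elements of $Z$. Cutting $Z'$ into groups of $r$ consecutive elements therefore partitions it into short sets. In the absorbers of these sets take the factor which covers the roots, and in all other absorbers take the factor which does not. This completes an $F$-factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matching}(ii)]
We may assume that $\eps<1$. Suppose that an algorithm succeeds with probability $\rho=\rho(n)$. Take $n^{k/2-\eps/2}$ random $k$-sparse vectors in dimension $n$ and split them into two halves. In each half, the vectors without negative entries are the indicator vectors of random $k$-sets. For each half, draw $M\sim\mathrm{Bin}(\binom nk,p)$ and keep the first $M$ distinct such sets; a.a.s.\ there are enough. Up to total variation distance $o(1)$, we get two independent copies of $\Gknp$. With probability at least $\rho^2-o(1)$ the algorithm finds a perfect matching in both. Giving coefficient $1$ to the edges of one matching and $-1$ to those of the other yields a relation of weight $2n/k$. By Lemma \ref{lem:relation}, $\rho=o(1)$.
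\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clique}(ii) and Theorem \ref{thm:general}]
In both cases there are $\delta\in(0,1)$ and $N=N(n)=n^{\Theta(1)}$ for which we can tie the random (hyper)graph to $N^{r-\delta}$ random words of length $r$ over $A_N$. For Theorem \ref{thm:clique}(ii) this is Lemma \ref{lem:tie_clique}. For Theorem \ref{thm:general}, take $\eps$ and $\eta$ from Lemma \ref{lem:tie_general}, and let $N=\lfloor\sqrt{n/8}\rfloor$ and $\delta=\eta/4$. Then $|A_N|\le n/2$, and the first half of the list has more than $n^{9/8}$ words. The second half a.a.s.\ contains $\Omega(N^{r-1-\delta})\gg n^{1-\eta/4}$ words beginning with a zero letter. Deleting this letter gives random words of length $r-1$ with the same values, so Lemma \ref{lem:tie_general} applies.

Suppose that a polynomial-time algorithm finds a factor with probability at least $\rho>0$ for infinitely many $n$. Let $t=2r$, and suppose we are given $N^{t/2-\delta/(2t)}$ random $t$-sparse vectors in dimension $(\binom t2+1)N$. Convert them into words using Lemma \ref{lem:words}. For each of the polynomially many $n$ with $N(n)=N$, tie a random (hyper)graph on $[n]$ to these words and run the algorithm on it. For infinitely many $N$, with probability at least $\rho-o(1)$ we obtain a factor, and hence a relation of weight at most $n$ among the values of the words. These values are sums of disjoint sets of $t$ input vectors. We therefore get a relation of weight at most $tn=N^{O(1)}$ among the input vectors, contradicting Lemma \ref{lem:relation}.
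\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Call the last $r$ of the $N$ coordinates \emph{spare}. Let $A=[N-r]\times\Z_q$, where the letter $(i,c)$ has value $c\,\be_i\in\Z_q^{N-r}$ and $\overline{(i,c)}=(i,-c)$. Let $n=2rNq$, so that $|A|\le n/2$.

We first turn input vectors into words. Let $0\le j\le r$. Since $q\ge N$, the value of a random word of length $r$ has exactly $r-j$ nonzero entries with probability $O(N^{-j})$, and in that case it is uniform among such vectors. An input vector has exactly $j$ nonzero spare entries with probability $\Theta(N^{-j})$, and in that case its non-spare part is uniform among the same vectors. We can therefore produce a random word as follows. Draw $j$ with the first of these two distributions, and take the next unused input vector with $j$ nonzero spare entries. Then choose uniformly, by enumeration, a word whose value is the non-spare part of this vector.

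A.a.s.\ $M\log^2N$ input vectors suffice for $M$ words. Indeed, if $MN^{-j}\le1/\log N$, then a.a.s.\ $j$ is never drawn. Otherwise it is a.a.s.\ drawn at most $MN^{-j}\log N$ times, by Markov's inequality, while there are $\Omega(MN^{-j}\log^2N)$ suitable vectors, by Chernoff's inequality.

A $1/q$ fraction of the letters are zero letters. As in the previous proof, $M=n^{9/8}+2qn^{1-\eta/4}$ words a.a.s.\ suffice for Lemma \ref{lem:tie_general}, and $M\le Nq^2\cdot N^{-\Omega(1)}$. Running the factor algorithm, with probability $\Omega(1)$ we obtain a nonempty set $I$ of at most $n$ samples such that $\mathbf u_I=\sum_{i\in I}\ba_i$ is supported on the spare coordinates. Repeating this $O(\log N)$ times with fresh samples, we a.a.s.\ obtain $L=\lceil(r+1)\log_2q\rceil$ disjoint sets of this kind. We use fewer than $Nq^2$ samples in total.

Accept if there is $\mathbf y\in\Z_q^N$, supported on the spare coordinates, such that $\sum_{i\in I}b_i-\langle\mathbf u_I,\mathbf y\rangle$ is within $q/8$ of a multiple of $q$ for all $L$ sets $I$. There are only $q^r$ candidates to check. In the planted case, by Chebyshev's inequality, the spare part of $\mathbf s$ fails this test with probability at most $64L\sigma^2n/q^2=O(1/\log N)$. In the null case the $L$ sums are independent and uniform, so we accept with probability at most $q^r2^{-L}\le1/q$.
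\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Under Hypothesis \ref{hyp}, the absorbing method gives the best exponent that any efficient algorithm can achieve for clique factors and for perfect matchings. In particular, the expectation-threshold theorems \cite{FKNP,PP} have no algorithmic version even for spanning graphs of maximum degree two. The reductions use the factor algorithm as a black box. They therefore also exclude quantum or quasi-polynomial algorithms, provided that the hypothesis holds against such algorithms. It would be very interesting to derive the same conclusions from a worst-case assumption.

Theorem \ref{thm:general} does not identify the right exponent for general $F$. A natural guess is that it is always determined by the infimum of $m(Q,\bx)$ over $F$-absorbers.

Our method does not apply to Hamilton cycles in hypergraphs. For loose cycles, the sum of the edge vectors depends on which vertices are covered twice, so two cycles give no relation. For tight cycles, the number of edges at the threshold is already beyond the range of Hypothesis \ref{hyp}. We thus do not settle the questions of Dudek and Frieze \cite{DF} and of Nenadov and \v Skori\'c \cite{NS} on finding these cycles, or powers of Hamilton cycles, in polynomial time at their thresholds.

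\begin{thebibliography}{99}

\bibitem{ABK} S.~Agrawal, A.~Bagchi and R.~Kumar. Spectral method attacks sparse LWE, sparse LPN and beyond. arXiv:2603.27190, 2026.

\bibitem{Ajtai} M.~Ajtai. Generating hard instances of lattice problems. In \emph{Proc.\ STOC}, 1996.

\bibitem{Alekhnovich} M.~Alekhnovich. More on average case vs approximation complexity. In \emph{Proc.\ FOCS}, 2003.

\bibitem{ABKP} P.~Allen, J.~B\"ottcher, Y.~Kohayakawa and Y.~Person. Tight Hamilton cycles in random hypergraphs. \emph{Random Structures Algorithms} 46 (2015).

\bibitem{AKPP} P.~Allen, C.~Koch, O.~Parczyk and Y.~Person. Finding tight Hamilton cycles in random hypergraphs faster. \emph{Combin.\ Probab.\ Comput.} 30 (2021).

\bibitem{BBTV} K.~Bangachev, G.~Bresler, S.~Tiegel and V.~Vaikuntanathan. Near-optimal time-sparsity trade-offs for solving noisy linear equations. arXiv:2411.12512, 2024.

\bibitem{BH} G.~Bresler and A.~Harbuzova. Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016, 2026.

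\bibitem{DF} A.~Dudek and A.~Frieze. Tight Hamilton cycles in random uniform hypergraphs. \emph{Random Structures Algorithms} 42 (2013).

\bibitem{ES} P.~Erd\H os and H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss.\ Z.\ Martin-Luther-Univ.\ Halle-Wittenberg Math.-Natur.\ Reihe} 12 (1963).

\bibitem{FK} A.~Ferber and M.~Kwan. Dirac-type theorems in random hypergraphs. \emph{J.\ Combin.\ Theory Ser.\ B} 155 (2022).

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park. Thresholds versus fractional expectation-thresholds. \emph{Ann.\ of Math.} 194 (2021).

\bibitem{Gamarnik} D.~Gamarnik. The overlap gap property: a geometric barrier to optimizing over random structures. arXiv:2109.14409, 2021.

\bibitem{Heckel} A.~Heckel. Random triangles in random graphs. \emph{Random Structures Algorithms} 59 (2021).

\bibitem{JLS} A.~Jain, H.~Lin and S.~Saha. A systematic study of sparse LWE. In \emph{Proc.\ CRYPTO}, 2024. Cryptology ePrint Archive 2024/1589.

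\bibitem{JLR} S.~Janson, T.~\L uczak and A.~Ruci\'nski. \emph{Random Graphs}. Wiley, 2000.

\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu. Factors in random graphs. \emph{Random Structures Algorithms} 33 (2008).

\bibitem{Kahn} J.~Kahn. Hitting times for Shamir's problem. \emph{Trans.\ Amer.\ Math.\ Soc.} 375 (2022).

\bibitem{KY} A.~Kostochka and M.~Yancey. Ore's conjecture on color-critical graphs is almost true. \emph{J.\ Combin.\ Theory Ser.\ B} 109 (2014).

\bibitem{Kri} M.~Krivelevich. Triangle factors in random graphs. \emph{Combin.\ Probab.\ Comput.} 6 (1997).

\bibitem{KO} D.~K\"uhn and D.~Osthus. On P\'osa's conjecture for random graphs. \emph{SIAM J.\ Discrete Math.} 26 (2012).

\bibitem{Montgomery} R.~Montgomery. Spanning trees in random graphs. \emph{Adv.\ Math.} 356 (2019).

\bibitem{NS} R.~Nenadov and N.~\v Skori\'c. Powers of Hamilton cycles in random graphs and tight Hamilton cycles in random hypergraphs. \emph{Random Structures Algorithms} 54 (2019).

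\bibitem{PP} J.~Park and H.~T.~Pham. A proof of the Kahn--Kalai conjecture. \emph{J.\ Amer.\ Math.\ Soc.} 37 (2024).

\bibitem{Regev} O.~Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J.\ ACM} 56 (2009).

\bibitem{Riordan} O.~Riordan. Random cliques in random graphs and sharp thresholds for $F$-factors. \emph{Random Structures Algorithms} 61 (2022).

\bibitem{VV} N.~Vafa and V.~Vaikuntanathan. Symmetric perceptrons, number partitioning and lattices. In \emph{Proc.\ STOC}, 2025.

\end{thebibliography}

\end{document}
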